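\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{{\bf T}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\e}{\varepsilon}
\newcommand{\ord}{\mathop{\rm ord}}

\begin{document}

\title{{\bf Non-integrability of completely resonant nonlinear wave equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
We prove that every analytic first integral, on the energy space, of the wave
equation $u_{tt}-u_{xx}+f(u)=0$ with Dirichlet conditions is a function of the
energy. This holds for every analytic nonlinearity $f(u)=au^p+\dots$ with $p\ge3$
odd. No genericity of $f$ and no locality of the integral are assumed. The
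equation does have a second formal first integral. We show that, together with
the energy, it generates all formal first integrals, and that its Gevrey order is
exactly $1/(p-1)$. It follows that the exponentially small remainder of averaging
theory is optimal. The proofs use a functional equation for Fourier kernels, the
conformal covariance of the period map and the maximum principle in the Borel
plane.
\\[2mm]
Keywords: Nonlinear wave equation, complete resonance, first integrals,
divergence of normal forms, adiabatic invariants.
\\[1mm]
AMS subject classification: 35L71, 37K55, 37J30.

\section{Introduction}

This paper determines the analytic conserved quantities, near $u=0$, of
\begin{equation}\label{eq}
u_{tt}-u_{xx}+f(u)=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
The only hypothesis on the nonlinearity is
\begin{itemize}
\item $(F)$\ \ $f$ is real analytic near $0$ and $f(u)=au^p+O(u^{p+1})$, where
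$a\ne0$ and $p\ge3$ is an odd integer.
\end{itemize}
Thus $f$ is any analytic function, strictly monotone near $0$, with
$f(0)=f'(0)=0$. It need not be odd. All solutions of the linearized equation have
period $2\pi$, so (\ref{eq}) is completely resonant. Its flow on
$H^1_0(0,\pi)\times L^2(0,\pi)$ conserves the energy
$$
H=\int_0^\pi \frac{u_t^2}{2}+\frac{u_x^2}{2}+F(u)\,dx,\qquad F'=f,\quad F(0)=0 .
$$

When a finite dimensional Hamiltonian system is close to a periodic flow,
averaging produces a formal circle symmetry, and with it a second formal first
integral. The periodic orbits of Weinstein \cite{We} and Moser \cite{Mo} are, to
leading order, relative equilibria of this symmetry. Truncating the series gives
adiabatic invariants with an exponentially small error \cite{Ne,BG}. Since
Poincar\'e \cite{Po} one expects such series to diverge, and the energy to be the
only analytic integral. The general theorems in this direction \cite{Si,PM,Kr}
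concern generic Hamiltonians and do not decide the question for a given one.

The theory of small solutions of (\ref{eq}) rests on the same formal symmetry.
Bambusi and Paleari \cite{BP} continued non-degenerate periodic solutions of the
averaged equation, for strongly irrational frequencies. Berti and Bolle \cite{BB}
replaced non-degeneracy by a variational argument and treated general
nonlinearities. Sets of frequencies of positive measure were reached in
\cite{GMP,BB2}. Bambusi and Nekhoroshev \cite{BN}, and Paleari, Bambusi and
Cacciatori \cite{PBC}, pushed averaging up to an exponentially small remainder
and deduced stability over exponentially long times. The Cantor sets in the first
group of results and the finite times in the second come from the fact that the
symmetry is only known to be approximate. It is natural to ask whether it is exact
for some $f$, and whether (\ref{eq}) has any other hidden conservation law.
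Complete resonance alone does not exclude this: the Kirchhoff--Pohozaev equation
has the same linear part and infinitely many conserved quantities, see
\cite{BHMP}.

The known tests of integrability do not answer the question. The classification of
Zhiber and Shabat \cite{ZS} concerns local conservation laws, whereas the integral
produced by averaging is nonlocal. The test of Zakharov and Schulman \cite{ZSc}
looks for an obstruction at a finite order of perturbation theory. Here there is
none, since the formal integral exists to all orders and each of its terms is
continuous on the energy space.

Our main result, Theorem \ref{main}, is that for {\it every} $f$ satisfying $(F)$,
{\it every analytic first integral of (\ref{eq}) near the origin of the energy
space is a function of $H$}. To our knowledge this was not known for any such $f$,
including $f(u)=u^3$. We also describe precisely what survives at the formal
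level. There is a canonical formal integral $K$, and all formal integrals are power
series in $H$ and $K$ (Theorem \ref{formal}). The series $K$ diverges at the
largest possible rate: its Gevrey order is exactly $1/(p-1)$ (Theorem
\ref{gevrey}). Finally, the error $\exp(-c\e^{1-p})$ of averaging at amplitude
$\e$ cannot be improved, except for the value of $c$ (Theorem \ref{opt}).

Let us describe the arguments. The time $2\pi$ map $\Phi$ of (\ref{eq}) is tangent
to the identity, and $K$ is the Hamiltonian of its formal logarithm. The lowest
term of a formal integral is a polynomial integral of the averaged equation. We
classify these polynomials by splitting one Fourier mode into many very high
modes. This is in the spirit of the high energy limits used for scattering
amplitudes in \cite{GM}. The difference is that our kernels are arbitrary
functions of polynomial growth, not rational functions.

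The main difficulty is to prove divergence without knowing the higher Taylor
coefficients of $f$. A change of characteristic coordinates turns $f(u)$ into
$\rho(t+x)\rho(t-x)f(u)$, where $\rho$ is any positive periodic function of mean
one. It changes neither $\Phi$ nor $K$ in an essential way. On the other hand each
Taylor coefficient of $K$ is a polynomial in $\rho$. Bounds for real $\rho$
therefore extend to complex $\rho$, and to the limit $\rho\to\infty$. This use of
polynomial dependence on a parameter goes back to Il'yashenko \cite{Il} and
P\'erez-Marco \cite{PM}. Their parameter changes the system and gives generic
statements. Ours is a mere change of coordinates, and gives a statement about the
given $f$. In the limit only $au^p$ survives, and we arrive at
$$
u_{tt}-u_{xx}+a\,e^{i(p-1)t}u^p=0 .
$$
In a rotating frame this equation has a saddle-node. In imaginary time it is the
Lane--Emden equation in a sector with critical boundary behaviour, whose singular
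solutions are studied in \cite{BPV}. If $K$ converged, so would the formal center
manifold. As usual for a saddle-node \cite{MR}, we test this on the Borel
transform. The maximum principle shows that the transform is positive up to its
first resonance, and positivity forces a singularity there.

The case of even $p$, which is included in the existence theory of \cite{BB}, is
not covered here; see Remark \ref{rem:even}.

Section 2 introduces the period map and the series $K$. Section 3 classifies the
polynomial integrals of the averaged equation. Section 4 contains the results on
first integrals of (\ref{eq}), and Section 5 the optimality of the exponential
estimate. Three auxiliary lemmas are proved in the Appendix.

\section{The characteristic setting}

Put $\alpha:=1/(p-1)$, $\T:={\bf R}/2\pi\Z$, and
$$
X:=\Big\{g\in L^2(\T,\C)\ \Big|\ \int_\T g=0\Big\},\qquad
\Omega(g_1,g_2):=\int_\T\eta_1g_2 .
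$$
Here and below $\eta$ denotes a primitive of $g$. We write $B_r$ for the ball of
radius $r$ in $X$.

In the variables $\xi=t+x$, $\zeta=t-x$ we consider, for smooth $\rho:\T\to\C$,
\begin{equation}\label{eqrho}
4u_{\xi\zeta}+\rho(\xi)\rho(\zeta)f(u)=0\quad(0<\xi-\zeta<2\pi),\qquad
u(\zeta,\zeta)=u(\zeta+2\pi,\zeta)=0 .
\end{equation}
Equation (\ref{eq}) is the case $\rho=1$. We describe a solution by its datum
$g:=u_\xi(\cdot,0)\in X$ on the characteristic $\zeta=0$. Let $w(\cdot,\zeta)$ and
$g(\cdot,\zeta)$ be the $2\pi$-periodic extensions of $u(\cdot,\zeta)$ and
$u_\xi(\cdot,\zeta)$. For $s,\zeta\in[0,2\pi]$, problem (\ref{eqrho}) reads
\begin{equation}\label{int}
\begin{aligned}
g(s,\zeta)&=g(s)-\frac{\rho(s)}4\int_0^\zeta\rho(r)f(w(s,r))\,dr
+{\bf 1}_{s<\zeta}\,\frac{\rho(s)}4\int_0^{2\pi}\rho(r)f(w(r,s))\,dr,\\
w(s,\zeta)&=\int_\zeta^sg(r,\zeta)\,dr .
\end{aligned}
\end{equation}
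The last term of the first line accounts for the reflection at the boundary. The
{\it period map} is $\Phi_\rho(g):=g(\cdot,2\pi)$. We omit the index $\rho$ when
$\rho=1$.

\begin{lemma}\label{chart}
For small $g\in X$, (\ref{int}) has a unique small solution. Both
$w\in C([0,2\pi]^2)$ and $\Phi_\rho(g)-g\in L^\infty$ depend analytically on
$\eta\in C(\T)$, and $\Phi_\rho$ preserves $\Omega$.

For $\rho=1$, the map from Cauchy data to $g$ is an analytic chart near the origin
of the energy space. In this chart the flow of (\ref{eq}) is
$T_tg=g(\cdot+t,t)$, $0\le t\le2\pi$. It preserves $\Omega$, $T_{2\pi}=\Phi$, and
\begin{equation}\label{H}
H(g)=E(g)+\frac12\int_0^{2\pi}F\Big(\int_0^sg\Big)ds,\qquad E(g):=\int_\T g^2 .
\end{equation}
\end{lemma}

A {\it formal series} is a sum $U=\sum U_n$ of continuous homogeneous polynomials
of degree $n$ between Banach spaces. We let $\|U_n\|$ be the supremum on the unit
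ball. Analytic functions near $0$ are the convergent series, those with
$\|U_n\|^{1/n}=O(1)$. A {\it formal first integral} is a scalar formal series $J$
on $X$ with $J\circ T_t=J$ for $0\le t\le 2\pi$.

Since $p$ is odd, (\ref{int}) gives $\Phi={\rm Id}+\Phi_p+O(\|g\|^{p+1})$, where
\begin{equation}\label{Phip}
\Phi_p(g)(s)=-\frac a2\int_\T(\eta(s)-\eta(r))^p\,dr .
\end{equation}
As for any map tangent to the identity, each Taylor term of the iterate
$\Phi_\rho^m$ is a polynomial in $m$. The formal logarithm $\Lambda_\rho$ of
$\Phi_\rho$ is the derivative of $\Phi_\rho^m$ at $m=0$. By Newton's interpolation
formula (used in this context in \cite{GV}), its term of degree $n$ is
\begin{equation}\label{log}
\Lambda_{\rho,n}=\sum_{l=1}^n\frac1l\sum_{m=0}^l(-1)^{m+1}\binom lm(\Phi_\rho^m)_n .
\end{equation}
We define $K_\rho=\sum_{n\ge p+1}K_{\rho,n}$ by
$$
K_{\rho,n+1}(g):=\frac{1}{n+1}\Omega(\Lambda_{\rho,n}(g),g)
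=-\frac1{n+1}\int_\T\eta\,\Lambda_{\rho,n}(g).
$$
Let $K^0_\rho$ be the same series for the pure power $f(u)=au^p$. For $\rho=1$ the
lowest term of $K$ is the averaged Hamiltonian
$$
Z(g):=K_{p+1}(g)=\frac a{4(p+1)}\int_{\T^2}(\eta(s)-\eta(r))^{p+1}\,ds\,dr .
$$

\begin{lemma}\label{K}
\begin{itemize}
\item[(i)] $dK_\rho(g)[h]=\Omega(\Lambda_\rho(g),h)$.
\item[(ii)] $K$ is a formal first integral, and each $K_n$ is a continuous function
of $\eta\in C(\T)$.
\item[(iii)] $\|K_n\|\le(Cn^\alpha)^n$.
\item[(iv)] $K_{\rho,n}$ is a polynomial in $\rho$, and
$\tau^{-2\alpha(n-2)}K_{\tau\rho,n}\to K^0_{\rho,n}$ as $\tau\to+\infty$.
\item[(v)] Let $\rho>0$ have mean one. Put $\phi(s):=\int_0^s\rho$ and
$C_\rho g:=\rho\,(g\circ\phi)$. Then $K_\rho\circ C_\rho=K$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Differentiate $(\Phi_\rho^m)^*\Omega=\Omega$ at $m=0$. This shows that
$\Omega(d\Lambda_{\rho,n}h,h')$ is symmetric in $h,h'$. Euler's identity then gives
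(i).

(ii) $T_t$ commutes with $\Phi$, hence with $\Lambda$, and it preserves $\Omega$. By
(i), $d(K\circ T_t)=dK$. The continuity follows from Lemma \ref{chart} and
(\ref{log}).

(iii) We have $d\Phi-{\rm Id}=O(\|g\|^{p-1})$. Hence, for a small $c_0>0$ and
$r:=c_0n^{-\alpha}$,
\begin{equation}\label{iter}
\Phi^m(B_r)\subset B_{2r}\quad(m\le n),\qquad
\|d\Phi\|\le1+\frac1{2n}\ \hbox{ on }B_{3r}.
\end{equation}
Cauchy's estimate and (\ref{log}) give $\|\Lambda_n\|\le2^{n+2}r^{1-n}$.

(iv) Polynomial dependence follows by solving (\ref{int}) degree by degree. The
substitution $(\rho,u)\to(\tau\rho,\tau^{-2\alpha}u)$ amounts to replacing $f$ by
$\tau^{2+2\alpha}f(\tau^{-2\alpha}u)$, whose Taylor coefficients tend to those of
$au^p$.

(v) If $w$ solves (\ref{int}) with $\rho=1$ and datum $g$, then
$w(\phi(s),\phi(\zeta))$ solves it with $\rho$ and datum $C_\rho g$. So
$\Phi_\rho\circ C_\rho=C_\rho\circ\Phi$. Moreover $C_\rho$ preserves $\Omega$.
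\end{proof}

We say that a formal series is {\it of class $\G$} if
$\|U_n\|^{1/n}=o(n^\alpha)$. Convergent series are of class $\G$.

\begin{lemma}\label{classG}
The class $\G$ is stable under products, derivatives, composition, inversion and
the implicit function theorem. In one variable it is also stable under integration
and under division by the variable.
\end{lemma}

\section{An abstract result}

The purpose of this section is the following classification.

\begin{proposition}\label{class}
Let $P$ be a continuous homogeneous polynomial on $X$. Assume that $P$ is invariant
under translations of $\T$ and that $dP(g)[\Phi_p(g)]=0$ for all $g$. Then $P$ is a
polynomial in $E$ and $Z$.
\end{proposition}

We first study the functional equation which underlies it. Let $j=(j_i)$ be a
finite family of integers. We write $|j|:=\sum|j_i|$ and $j_S:=\sum_{i\in S}j_i$.
We denote by $j/S$ the family obtained by {\it merging} the entries in $S$, that
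is, by replacing them with their sum.

Fix $n\in\Z$ and a finite set $\F\subset\Z$ containing $0$. The family $j$ is {\it
generic} if its sum is $n$ and $j_S\notin\F$ for every nonempty proper subset $S$.
A {\it kernel with $k$ legs} is a symmetric function $R$ of the generic families
with $k$ entries. If $n=0$ we require $k\ge2$. We define a kernel with $k+p-1$
legs by
$$
(DR)(j):=\sum_{\#T=p}\frac{R(j/T)}{j_T}.
$$
We write $1_d$ for the kernel with $d$ legs which is identically $1$.

For the induction we need a quantitative language. Consider a collection of data
$(n,\F,R,\lambda,W)$, with $\lambda\ge1$ and $W\ge1+|n|$, in which $k$ is fixed and
$\#\F$ is bounded. Let $U$ be a quantity depending on the data and on integer
variables $j$. Its {\it order} $\ord U$ is the infimum of the numbers $\beta$ for
which there is $C$ with
$$
|U|\le C\lambda^\beta(W+|j|)^C
$$
throughout the collection. We write $U\approx V$ if $\ord(U-V)<0$. Clearly
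$\ord DR\le\ord R$.

\begin{lemma}\label{kernel}
(i) If $n\ne0$ throughout the collection and $\ord R<\infty$, then
$\ord R\le\ord DR$.

(ii) Let $n=0$ and let $R$ be a kernel of polynomial growth with $DR=0$. If $k=2$,
then $R=c\,j_1^2$. If $k=p+1$, then $R$ is constant. In all other cases $R=0$.
\end{lemma}

\begin{proof}
We prove both statements together, by induction on $k$. Multiplying $R$ by a power
of $\lambda$, we see that for (i) it suffices to deduce $R\approx0$ from
\begin{equation}\label{hyp}
\ord R\le0,\qquad DR\approx0 .
\end{equation}
For (ii) we take the collection formed by the same $R$, with $W=1$ and all
$\lambda\ge1$; then (\ref{hyp}) holds too. Data with bounded $\lambda$ play no
role.

We often use the following remark. A nonzero polynomial of bounded degree in
boundedly many variables is nonzero at some integer point of bounded size. Hence
auxiliary entries can be chosen of polynomial size, in such a way that the partial
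sums which depend on the choice avoid $\F$. We can also arrange that a given
nonzero rational function, of the kind met below, does not vanish. The inverse of
its value is then polynomially bounded. We put $\F':=\F\cup(n-\F)$.

\smallskip
{\it Step 0: $k\le2$.} If $k=1$, then $DR=R(n)/n$ and there is nothing to prove.
Let $k=2$ and $q(x):=R(x,n-x)/(n-x)$ for $x\notin\F'$. Then
$\sum_{i=1}^{p+1}q(j_i)\approx0$ for generic $j$.

Suppose that $x_1+x_2=x_3+x_4$, and that this number and the four $x_i$ lie outside
$\F'$. Completing the two pairs by the same $p-1\ge2$ entries gives
$q(x_1)+q(x_2)\approx q(x_3)+q(x_4)$. By comparison with an auxiliary point,
$q(x+t)-q(x)$ is therefore independent of $x$ up to $\approx$. It is then additive
in $t$ up to $\approx$, and adding $|t|$ errors gives $q(x)\approx c_1x+c_2$. The
symmetry $(n-x)q(x)=xq(n-x)$ yields $c_2\approx0$, and the equation yields
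$nc_1\approx0$. This proves (i) and (ii) for $k=2$.

\smallskip
{\it Step 1: the form of $R$.} Let $k\ge3$, and write $k-1=d+m(p-1)$ with
$2\le d\le p$ and $m\ge0$. We claim that, for some $c(x)$,
\begin{equation}\label{form}
R(x,y)\approx c(x)A(y),\qquad A:=D^m1_d .
\end{equation}
Here $x$ is one entry, and $D$ acts on the family $y$ of the others, whose sum is
$n-x\ne0$.

Put $r_l:=p+l(p-1)$, $\kappa(r):=\lfloor(r-2)/(p-1)\rfloor$ and $L:=\kappa(k)$.
Thus $\kappa(r_l)=l$ and $\kappa(r_l+1)=l+1$. Also $r_l\le k-1$ for $l<L$, while
$r_L\ge k$. Let $b_l:=D^l1_p$, regarded as a kernel for $n=0$, $\F=\{0\}$. Since
$r_l$ is odd, (ii) for fewer than $k$ legs shows successively that
$b_1,\dots,b_L\ne0$. Fix a family $h^*$ with $b_L(h^*)\ne0$. Let $h$ range over the
finitely many families with at least two entries obtained from $h^*$ by repeated
merging, including $h^*$. Each $h$ has sum zero, and $h_S\ne0$ for nonempty proper
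$S$.

Let $\delta>0$ be small. Since $\#\F$ is bounded, for large $\lambda$ there is an
integer $N\in[\lambda^\delta,2\lambda^\delta]$ such that all these numbers $Nh_S$
are at distance more than $2c_*N$ from $\F$. Here $c_*>0$ is a constant. In the
rest of this step we measure orders in powers of $N$, which does not change the
relation $\approx$.

Let $h$ have $r$ entries, let $e\in\Z^r$ have sum $x$, and let $(x,y)$ be generic.
If $|e|+|y|\le c_*N$, the family $(Nh+e,y)$ is generic, and we set
$R_h(e,y):=R(Nh+e,y)$. Otherwise we set $R_h(e,y):=0$. These quantities have finite
order. When $|e|+|y|\le c_*N$ and $y$ has $k+p-1-r$ entries, the definition of $D$
gives
\begin{equation}\label{probe}
\begin{aligned}
(DR)(Nh+e,y)=DR_h(e,y)&+\sum_{S,T}\frac{R_{h/S}(e',y\setminus T)}{Nh_S+e_S+y_T}\\
&+\sum_{\#T=p-r}\frac{R(x+y_T,y\setminus T)}{x+y_T}.
\end{aligned}
\end{equation}
On the right, $D$ acts on $y$, and the first term is absent if $y$ has fewer than
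$p$ entries. In the first sum $S$ is a nonempty proper subset of $h$, $T$ is a
subset of $y$, and $\#S+\#T=p$. The family $e'$ is $e/S$ with $y_T$ added to the
merged entry. The second sum is present only if $r\le p$.

If $\delta$ is small, the left side of (\ref{probe}) has order less than $-k$. In
the first sum the reciprocal of the denominator is
$1/(Nh_S)+O((|e|+|y|)N^{-2})$. Finally, on the region $|e|+|y|>c_*N$ every quantity
of finite order has order $-\infty$. So we may disregard that region.

We first show, by induction on $r$, that
\begin{equation}\label{ord}
\ord R_h\le-\kappa(r)\qquad(2\le r\le k-1).
\end{equation}
In the first sum of (\ref{probe}), the terms with $\#S=1$ have order at most
$\ord R_h-1$. In the other terms $h/S$ has between $r-p+1$ and $r-1$ entries, so
their order is at most $-\kappa(r)$. The second sum has order at most $0$, and
$\kappa(r)=0$ when it is present. Now $R_h(e,\cdot)$ has $k-r$ legs and sum
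$n-x\neq0$. We apply (i) to it, with $\F\cup(\F-x)$, $N$ and $W+|e|$ in place of
$\F$, $\lambda$ and $W$. This gives $\ord R_h\le\max\{-\kappa(r),\ord R_h-1\}$,
and (\ref{ord}) follows.

Put $Y(y):=R(x,y)/x$. For $h$ with $r_l$ entries, $0\le l\le L$, define
$$
U_h:=Y\quad\hbox{if }l=0,\qquad
U_h(e,y):=\sum_{\#S=p}\frac{N^{l-1}R_{h/S}(e/S,y)}{h_S}\quad\hbox{if }l\ge1 .
$$
Multiply (\ref{probe}) by $N^l$. In a term of the first sum with $\#S<p$ and
$T\ne y$, the family $h/S$ has at most $k-1$ entries, and at least $r_{l-1}+1$ if
$l\ge1$. By (\ref{ord}) such a term is $\approx0$.

For $l<L$ there is no term with $T=y$, and we get $D(N^lR_h)\approx-U_h$. By
induction on $l$ it follows that
\begin{equation}\label{chain}
D^lU_h\approx(-1)^lb_l(h)\,Y\qquad(0\le l\le L).
\end{equation}
For $l=L$ the family $y$ has $d_0:=k-1-L(p-1)$ entries, with $1\le d_0\le p-1$. So
the term $DR_h$ is absent. The terms with $T=y$ depend on $y$ only through its sum
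$n-x$. Hence $U_{h^*}(e,y)\approx c(e)$ for some function $c$. Take
$e=(x,0,\dots,0)$ and apply $D^L$. Since $b_L(h^*)\ne0$, (\ref{chain}) shows that
$Y$ is, up to $\approx$, a function of $x$ times $D^L1_{d_0}$. If $d_0\ge2$, this is
(\ref{form}). If $d_0=1$, we obtain (\ref{form}) from $D1_1=1_p/(n-x)$.

\smallskip
{\it Step 2: $m=0$.} Now $R(x,y)\approx c(x)$. By symmetry, $c(x)\approx c(x')$
whenever $x,x',x+x'\notin\F'$. Thus $R\approx c$ with $c$ independent of $x$, and
$c\sum_{\#T=p}1/j_T\approx0$. Unless $n=0$ and $k=p+1$, the hyperplanes $j_T=0$ are
distinct. The sum is then a nonzero rational function, and $c\approx0$. This proves
the lemma for $m=0$.

\smallskip
{\it Step 3: $m\ge1$.} Expanding $D^m$ expresses $A$ as a sum over sequences of $m$
mergings. Each term is a product of $m$ factors $1/y_S$. The sets $S$ are distinct
proper subsets, pairwise nested or disjoint, with $\#S\ge p$ and
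$\#S\equiv1\pmod{p-1}$.

Fix $x\notin\F'$. Choose a bounded $x'$ with $x',x+x'\notin\F'$ and
$x'\notin\{x,x\pm n\}$. Let $z$ be a variable family with $k-2\ge p$ entries and sum
$n-x-x'$. By (\ref{form}) and symmetry,
\begin{equation}\label{sym}
c(x)A(x',z)\approx c(x')A(x,z).
\end{equation}

Suppose first that $n\ne0$ or $d<p$. Take $T\subset z$ with $p-1$ entries, and
consider the hyperplane $z_T=-x'$. A partial sum which is not constant in $z$ can be
constant on this hyperplane only if its $z$-part is $T$ or $z\setminus T$. For the
family $(x',z)$ these sums equal $-x'$, $0$, $n-x$ and $n-x+x'$. Only the second
vanishes, so $A(x',z)$ has at most a simple pole there. The residue depends only on
the entries of $z\setminus T$, whose sum is $n-x$. It is nonzero, because its terms
have the same sign when all these entries have the sign of $n-x$.

For the family $(x,z)$ the four sums equal $-x'$, $x-x'$, $n-x$ and $n$. The last
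one involves $k-p$ entries, so it occurs in $A$ only if $d=p$. Hence $A(x,z)$ has no
pole on this hyperplane. It is not identically zero, since by the same argument it
has a pole on $z_T=-x$. The two rational functions in (\ref{sym}) are thus linearly
independent. Evaluating (\ref{sym}) at two suitable families $z$ and eliminating
$c(x')$ gives $c(x)\approx0$. Hence $R\approx0$.

There remains the case $n=0$, $d=p$, which occurs only in (ii). Letting
$\lambda\to\infty$, we may assume that (\ref{form}) is an equality. Then (\ref{sym})
is an identity of rational functions of $z$. Take $S\subset z$ with $k-p$ entries;
it is a proper subset. On the hyperplane $z_S=0$, both $A(x',z)$ and $A(x,z)$ have a
simple pole, with the same residue $b_{m-1}(z|_S)\not\equiv0$. Hence $c(x)=c(x')$,
and $c$ is constant. For a generic family $(x,y)$ with $k+p-1$ entries, the equation
$DR=0$ now reads
$$
c\,\Big(DA(y)-\sum_{\#S=k-1}\frac{A(y|_S)}{y_S}\Big)=0 .
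$$
Choose all entries of $y$ positive. Then $DA=D^{m+1}1_p$ is a sum of positive terms,
one for each sequence of $m+1$ mergings. The subtracted sum consists of the
sequences which leave $p-1$ entries untouched. As $m\ge1$, there are other
sequences. Therefore $c=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{class}]
Let $k\ge1$ be the degree of $P$, and write $\eta=\sum_{j\ne0}\eta_je^{ijs}$. For a
family $j$ of $k$ nonzero integers put
$R(j):=\partial^kP/\partial\eta_{j_1}\cdots\partial\eta_{j_k}$. This function is
symmetric and has polynomial growth. It vanishes unless the sum of $j$ is zero.
Differentiating $dP[\Phi_p]=0$ and using (\ref{Phip}), we get, for families of
$k+p-1$ nonzero integers,
\begin{equation}\label{full}
\sum_{\#T=p,\ j_T\ne0}\frac{c_T}{j_T}R(j/T)=0,\qquad
c_T:=\sum_{S\subset T,\ j_S=0}(-1)^{\#S}.
\end{equation}
Let $\nu(j)$ be the number of subsets $S$ with $j_S=0$, including the empty set.
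Assume that $R(j)=0$ whenever $\nu(j)<\nu_0$. We show that, after subtracting from
$P$ a multiple of a monomial in $E$ and $Z$, the same holds whenever
$\nu(j)\le\nu_0$. The subtraction preserves the hypotheses on $P$, because $E$ and
$Z$ are the lowest terms of the formal integrals $H$ and $K$. Since $\nu\le2^k$,
this will prove the proposition.

Let $j^0$ have sum zero and $\nu(j^0)=\nu_0$. Divide its entries into groups, two
entries being in the same group if no subset of sum zero separates them. Let
$n_1,\dots,n_b$ be the sums of the groups. Call a family of nonzero integers {\it
admissible} if it is divided into $b$ nonempty groups with sums $n_1,\dots,n_b$, and
every subset of sum zero is a union of groups. Then $j^0$ is admissible, and all
admissible families have $\nu=\nu_0$.

Apply (\ref{full}) to an admissible family. If $T$ meets two groups, some subset of
sum zero splits $T$. Then $\nu(j/T)<\nu_0$, and the term vanishes. If $T$ lies in
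one group and $j_T\ne0$, then $c_T=1$ and $j/T$ is admissible.

Fix the family $o$ formed by all groups except the first. As a function of the
first group, $R$ is a kernel $R_o$ for $n=n_1$ and $\F=\{-o_S\}$, where $S$ runs
over all subsets of $o$. Equation (\ref{full}) becomes
$$
DR_o=-\sum_T\frac{R_{o/T}}{o_T},
$$
where $T$ runs over the $p$-subsets of the other groups with $o_T\ne0$. We claim
that $R_o=0$ if $n_1\ne0$, and that $R_o$ has the form given in Lemma
\ref{kernel}(ii) if $n_1=0$. We argue by induction on the number of entries of $o$.
The kernels $R_{o/T}$ have $p-1$ more legs than $R_o$. So the right side vanishes,
except possibly when $n_1=0$ and $R_o$ has two legs. In that case it is constant,
while the left side is odd under $j\to-j$; so it vanishes again. Lemma \ref{kernel}
now proves the claim.

The same applies to each group. Hence $R(j^0)=0$ unless all groups have sum zero and
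have either $2$ or $p+1$ entries. In that case $\nu_0=2^b$. The numbers $a_1$ and
$a_2$ of groups of the two sizes are determined by $a_1+a_2=b$ and
$2a_1+(p+1)a_2=k$. Let $\Pi(j)$ be the product of $x^2$ over the groups of the form
$(x,-x)$. The quotient $R/\Pi$ does not change when one group is replaced by another
of the same size, admissibility being preserved. Any two admissible families of this
type can be joined by such moves, through a third one in general position. So
$R/\Pi$ is a constant.

Finally, the kernel of $E^{a_1}Z^{a_2}$ is supported on families which split into
$a_1$ pairs and $a_2$ sets of $p+1$ entries, all of sum zero. These families have
$\nu\ge2^b$. On those with $\nu=2^b$ the kernel is a nonzero constant times $\Pi$.
Subtracting a suitable multiple of $E^{a_1}Z^{a_2}$ completes the induction.
\end{proof}

\section{Applications to nonlinear wave equations}

\subsection{Formal first integrals}

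\begin{theorem}\label{formal}
Let $f$ satisfy $(F)$. Every formal first integral of (\ref{eq}) has the form
$\Psi(H,K)$, where $\Psi$ is a formal power series in two variables.
\end{theorem}

\begin{proof}
Let $P$ be the lowest term of a formal first integral $J$. The linear part of $T_t$
is a translation, so $P$ is translation invariant. The lowest possible term of
$J\circ\Phi-J$ is $dP[\Phi_p]$, so this vanishes. By Proposition \ref{class},
$P=Q(E,Z)$ for a weighted homogeneous polynomial $Q$. Then $J-Q(H,K)$ is a formal
first integral which starts at a higher degree, and we iterate.
\end{proof}

\subsection{Reduction to a pure power}

Since $p$ is odd, $k_*:=(p-1)/2$ is an integer. Put
$$
\rho_*(s):=e^{ik_*s},\qquad K^*:=K^0_{\rho_*}.
$$
The series $K^*$ depends only on $a$ and $p$.

\begin{proposition}\label{red}
(i) If $K$ is of class $\G$, so is $K^*$.

(ii) If $\psi(K)$ converges for some nonconstant formal power series $\psi$, then
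$K^*$ converges.
\end{proposition}

\begin{proof}
We may assume that $\psi(\kappa)=\kappa^r+O(\kappa^{r+1})$ with $r\ge1$. For (i) we
take $\psi(\kappa)=\kappa$. Fix $g$ with $\|g\|\le1$, and let $Q_n(\rho)$ be the
value at $g$ of the term of degree $n$ of $\psi(K_\rho)$. By Lemma \ref{K}(iv), $Q_n$
is a polynomial in $\rho$ of degree at most $2\alpha(n-2r)\le n$. Its homogeneous
part of degree $2\alpha(n-2r)$ is $((K^0_\rho)^r)_n(g)$.

Take $\rho=1+\tau_1\cos k_*s+\tau_2\sin k_*s$ with $\tau_1,\tau_2\in[-1/4,1/4]$. Then
$\rho\ge1/2$ and $\|C_\rho^{-1}\|\le2$. By Lemma \ref{K}(v),
$$
|Q_n(\rho)|\le2^n\|\psi(K)_n\| .
$$
A polynomial of degree at most $n$ in $(\tau_1,\tau_2)$, bounded by $M$ on this
square, has all its coefficients bounded by $C^nM$, with an absolute constant $C$.
Evaluating its homogeneous part of degree $2\alpha(n-2r)$ at
$(\tau_1,\tau_2)=(1,i)$, we obtain, with a larger $C$,
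$$
\|((K^*)^r)_n\|\le C^n\|\psi(K)_n\| .
$$
This proves (i).

In case (ii) it shows that $(K^*)^r$ converges. A formal series in one variable whose
$r$-th power converges is convergent. So $K^*$ has a positive radius of convergence
on every complex line through $0$. By Baire's theorem, one of the closed sets
$\{g\ |\ |K^*_n(g)|\le M^n\ \hbox{for all }n\}$ contains a closed ball, say of center
$g_0$ and radius $\delta$. Since $K^*_n(h)$ is the coefficient of $z^n$ in
$K^*_n(g_0+zh)$, Cauchy's estimate gives $\|K^*_n\|\le(M/\delta)^n$.
\end{proof}

\subsection{Divergence}

We use the convolution $(\varphi_1*\varphi_2)(\mu):=\int_0^\mu
\varphi_1(\mu-\mu')\varphi_2(\mu')\,d\mu'$.

\begin{lemma}\label{lap}
Let $a_1>0$ and $a_2\in{\bf R}$. There is a continuous real function $\varphi$ on
$(0,\infty)$ such that
$$
\mu\varphi=a_1\varphi^{*p}+a_2\varphi^{*(2p-1)},\qquad
\varphi(\mu)=c\,\mu^{\alpha-1}(1+O(\mu^\alpha))\quad\hbox{as }\mu\to0,
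$$
with $c>0$.
\end{lemma}

\begin{proposition}\label{div}
$K^*$ is not of class $\G$.
\end{proposition}

\begin{proof}
For $\rho=\rho_*$ and $f=au^p$, problem (\ref{eqrho}) is
\begin{equation}\label{model}
u_{tt}-u_{xx}+a\,e^{i(p-1)t}u^p=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
Let $\Phi^*$ and $\Lambda^*$ be its period map and the logarithm of this map.

\smallskip
{\it Step 1: a formal center manifold.} There are unique real formal series
$$
V(y,x)=y\sin x+\sum_{n\ge2}y^nV_n(x),\qquad A(y)=\sum_{n\ge2}A_ny^n,
$$
with $V_n$ smooth, zero at $0$ and $\pi$, and orthogonal to $\sin x$, such that
\begin{equation}\label{cm}
-V_{xx}-(1-A(y)\partial_y)^2V=V^p .
\end{equation}
Indeed, at order $n$ this equation prescribes $-V_n''-V_n+2A_n\sin x$ in terms of
lower coefficients. One finds $A_n=0$ for $n<p$, and
$\pi A_p=\int_0^\pi\sin^{p+1}x\,dx>0$.

Let $y(t)$ be the formal solution of $\dot y=iA(y)$, $y(0)=y$. It is a power series
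in $y$ whose coefficients are polynomials in $t$. Choose $\beta\in\C$ with
$a\beta^{p-1}=-1$. By (\ref{cm}),
\begin{equation}\label{sol}
u(t,x):=\beta e^{-it}V(y(t),x)
\end{equation}
is a formal solution of (\ref{model}). Its characteristic datum is a formal series
$\gamma(y)=\frac\beta2ye^{-is}+O(y^2)$ with values in $X$. From (\ref{sol}), the
corresponding formal solution of (\ref{int}) satisfies
\begin{equation}\label{equiv}
e^{i\theta}g(\cdot+\theta,\theta)=\gamma(y(\theta)),\qquad0\le\theta\le2\pi .
\end{equation}
Taking $\theta=2\pi$ and iterating gives $(\Phi^*)^m(\gamma(y))=\gamma(y(2\pi m))$.
Differentiating at $m=0$, we get
\begin{equation}\label{tangent}
\Lambda^*(\gamma)=2\pi iA\gamma' .
\end{equation}
Next we differentiate (\ref{equiv}) at $\theta=0^+$, in the sense of distributions on
$\T$, using (\ref{int}). The result is $(\partial_s+i)\gamma+N(\gamma)=iA\gamma'$,
where
$$
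N(g):=-\frac a4\Big(\rho_*\eta^p-\delta_0\int_\T\rho_*\eta^p\Big),\qquad
\eta(s)=\int_0^sg ,
$$
is a continuous polynomial map from $X$ to $H^{-1}(\T)$. Therefore
\begin{equation}\label{fix}
(\partial_s+i)\gamma+N(\gamma)-\frac1{2\pi}\Lambda^*(\gamma)=0 .
\end{equation}

\smallskip
{\it Step 2: if $K^*$ is of class $\G$, so are $V$ and $A$.} Assume from now on that
$K^*$ is of class $\G$. By Lemma \ref{K}(i), $\Lambda^*$ is of class $\G$ as a series
with values in $H^{-1}(\T)$. Let $z$ be the coefficient of $e^{-is}$ in $\gamma$. It
is an invertible formal series in $y$. On the Fourier modes $j\notin\{0,-1\}$, the
operator $\partial_s+i$ is an isomorphism from $L^2$ to $H^{-1}$. Project (\ref{fix})
on these modes and apply Lemma \ref{classG}. It follows that $\gamma$, as a series in
$z$ with values in $X$, is of class $\G$.

By Lemma \ref{chart}, $u(\pi,x)=w(\pi+x,\pi-x)$ depends analytically on the datum.
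Hence $V(y(\pi),\cdot)\in C[0,\pi]$ is of class $\G$ in $z$. So is its $\sin x$
component $y(\pi)$, which is an invertible series in $z$. Taking $y(\pi)$ as the
variable shows that $V$ is of class $\G$, with values in $C[0,\pi]$.

By (\ref{tangent}), the vector field $A\partial_y$ is of class $\G$ in the coordinate
$z$, hence also in the coordinate $y(\pi)$. As it is invariant under its own flow,
its expression in the latter coordinate is again $A$. So $A$ is of class $\G$. By
(\ref{cm}), $V$ is then of class $\G$ with values in $C^2[0,\pi]$.

\smallskip
{\it Step 3: normalization of $A$.} A formal primitive of $1/A$ is
$y^{1-p}h(y)+c\log y$, with $h$ real and of class $\G$. Put $a_1:=A_p$ and
$a_2:=-cA_p^2$. A primitive of $1/(a_1Y^p+a_2Y^{2p-1})$ is $Y^{1-p}h_0(Y)+c\log Y$,
with $h_0$ convergent and $h_0(0)=h(0)\ne0$. The two primitives agree for $Y=yq(y)$ if
$$
q^{1-p}h_0(yq)+cy^{p-1}\log q=h(y).
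$$
By Lemma \ref{classG} this equation has a real solution $q=1+O(y)$ of class $\G$.
After this change of variable, (\ref{cm}) holds with $A(y)=a_1y^p+a_2y^{2p-1}$. The
series $V=\sum y^nV_n$ is still real and of class $\G$ in $C^2[0,\pi]$, with
$V_1=\sin x$ and $V_n(0)=V_n(\pi)=0$.

\smallskip
{\it Step 4: the Borel transform.} Let $\varphi$ be given by Lemma \ref{lap}. On
$(0,2]$ we have $|\varphi|\le C\mu^{\alpha-1}$. Hence, with a larger $C$,
$$
|\varphi^{*n}(\mu)|\le\frac{C^n\mu^{n\alpha-1}}{\Gamma(n\alpha)} .
$$
By Stirling's formula, for every series $\sum y^nU_n$ of class $\G$ without constant
term, the series $\sum\varphi^{*n}U_n$ converges absolutely in $L^1(0,2)$ and locally
uniformly on $(0,2]$. This transform turns products into convolutions. Multiplication
by $\mu$ is a derivation for convolution. So, by Lemma \ref{lap}, the transform turns
$A\partial_y$ into multiplication by $\mu$.

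Therefore $v(\mu,x):=\sum\varphi^{*n}(\mu)V_n(x)$ is real and continuous from $(0,2]$
to $C^2[0,\pi]$, vanishes at $x=0,\pi$, and satisfies
\begin{equation}\label{borel}
-v_{xx}-(1-\mu)^2v=v^{*p},\qquad
v=c\,\mu^{\alpha-1}\big(\sin x+O(\mu^\alpha)\big)\quad\hbox{as }\mu\to0 ,
\end{equation}
with $c>0$ and the remainder estimated in $C^2$.

Let ${\cal C}$ be the set of functions in $C^1[0,\pi]$ which vanish at the endpoints
and are bounded below by a positive multiple of $\sin x$. It is open among the $C^1$
functions vanishing at the endpoints. By (\ref{borel}), $v(\mu,\cdot)\in{\cal C}$ for
small $\mu$. Let $\mu_0\in(0,2]$ be maximal such that $v(\mu,\cdot)\in{\cal C}$ for
all $\mu\in(0,\mu_0)$. Then
$$
v^{*p}(\mu_0,x)>0\qquad\hbox{for }0<x<\pi .
$$
If $\mu_0<2$, then $(1-\mu_0)^2$ is below the first Dirichlet eigenvalue $1$. The
maximum principle and Hopf's lemma give $v(\mu_0,\cdot)\in{\cal C}$, which contradicts
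the maximality of $\mu_0$. So $\mu_0=2$. Multiplying (\ref{borel}) at $\mu=2$ by
$\sin x$ and integrating, we get
$$
0=\int_0^\pi v^{*p}(2,x)\sin x\,dx>0 .
$$
This contradiction proves the proposition.
\end{proof}

Lemma \ref{K}(iii) and Propositions \ref{red}(i) and \ref{div} give the exact rate of
divergence.

\begin{theorem}\label{gevrey}
Let $f$ satisfy $(F)$. Then
$$
0<\limsup_{n\to\infty}\ n^{-1/(p-1)}\|K_n\|^{1/n}<\infty .
$$
\end{theorem}

\subsection{Analytic first integrals}

The divergence of $K$ does not by itself exclude a convergent combination of $H$ and
$K$. We separate the two by adding a wave of very high frequency, which contributes
to $H$ but not to $K$.

\begin{theorem}\label{main}
Let $f$ satisfy $(F)$. Let $J$ be a real analytic function on a neighborhood of the
origin in $H^1_0(0,\pi)\times L^2(0,\pi)$, constant along the solutions of (\ref{eq})
as long as they stay in this neighborhood. Then $J=\chi(H)$ near the origin, for an
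analytic function $\chi$ of one variable.
\end{theorem}

\begin{proof}
In the chart of Lemma \ref{chart}, $J$ is a convergent formal first integral. By
Theorem \ref{formal}, $J=\Psi(H,K)$. For $g\in X$ and $b\in\C$ put
$g_N:=g+b\pi^{-1/2}\cos Ns$. As $N\to\infty$, $E(g_N)\to E(g)+b^2$, and
$\int_0^sg_N\to\int_0^sg$ uniformly. By (\ref{H}) and Lemma \ref{K}(ii), $J_n(g_N)$
tends to the term of degree $n$ in $(g,b)$ of the formal series
$\Psi(H(g)+b^2,K(g))$. This term is therefore bounded by $C^n(\|g\|+|b|)^n$.

So the series converges. As it is even in $b$, $\Psi(H(g)+e,K(g))$ is analytic in
$(g,e)$ near $0$. Replacing $e$ by $e-H(g)$, we see that
$$
\Psi(e,K(g))=\sum_{l\ge0}e^l\psi_l(K(g))
$$
is analytic too. In particular each $\psi_l(K)$ converges. By Propositions
\ref{red}(ii) and \ref{div}, each $\psi_l$ is constant. Hence $J=\chi(H)$, where
$\chi(e):=\Psi(e,0)$ converges.
\end{proof}

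\begin{remark}
No analytic canonical transformation $\tau$, tangent to the identity, puts $H$ in
Birkhoff normal form. Otherwise $E\circ\tau^{-1}$ would be a first integral, so that
$H\circ\tau=\chi(E)$ with $\chi'(0)=1$. The flow of $\chi(E)$ is
$g\mapsto g(\cdot+\chi'(E)t)$. Its time $2\pi$ map is analytic on a neighborhood of
$0$ in $X$ only if $\chi'\equiv1$. This would give $\Phi={\rm Id}$, contrary to
(\ref{Phip}).
\end{remark}

\begin{remark}\label{rem:even}
The condition $f'(0)=0$ cannot be dropped, as the linear Klein--Gordon equation and
the sine-Gordon equation show. We do not know whether Theorem \ref{main} holds for even
$p$. Oddness of $p$ is used twice: $\Phi_p$ vanishes for even $p$, and $\rho_*$ is then
not $2\pi$-periodic. Nor do we treat analytic integrals defined only on spaces of
smoother data, since the proof of Theorem \ref{main} uses that the sequence $g_N$ is
bounded.
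\end{remark}

\section{Optimality of the exponential estimate}

Averaging approximates the period map, at amplitude $\e$, by the time one map of an
autonomous vector field, with an error which is exponentially small in $\e^{1-p}$. See
\cite{Ne,BG} for the method and \cite{BN,PBC} for wave equations. The next result shows
that no choice of vector field gives a smaller order of error on complex balls.

\begin{theorem}\label{opt}
Let $f$ satisfy $(F)$. There are $c>0$ and a sequence of radii $\e\to0$ with the
following property. For every holomorphic vector field $Y:B_{2\e}\to B_\e$ with
$Y(0)=0$ and $dY(0)=0$, the time one map $e^Y$ satisfies
$$
\sup_{g\in B_\e}\|\Phi(g)-e^Y(g)\|\ge\exp(-c\,\e^{1-p}).
$$
\end{theorem}

\begin{proof}
By Theorem \ref{gevrey} there is $\theta>0$ such that
$\|\Lambda_n\|\ge(\theta n^\alpha)^n$ for infinitely many $n$. For such a large $n$,
take $r=c_0n^{-\alpha}$ as in (\ref{iter}), and $\e:=Mn^{-\alpha}$ with
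$M:=\max\{3c_0,1/\theta\}$. Cauchy's estimate gives
$\|Y_n\|\le(2\e)^{-n}\le\frac12(\theta n^\alpha)^n$.

Let $\delta$ be the supremum in the statement, and suppose that $2n\delta\le r$. By
(\ref{iter}), the first $n$ iterates of $e^Y$ starting in $B_r$ stay within distance
$2n\delta$ of those of $\Phi$. Formula (\ref{log}), applied to $e^Y$, gives $Y_n$.
Hence
$$
\tfrac12(\theta n^\alpha)^n\le\|\Lambda_n-Y_n\|\le2^{n+2}n\,\delta\,r^{-n}.
$$
In all cases, therefore,
$\delta\ge\min\{r/2n,\ (\theta c_0/2)^n/8n\}\ge e^{-Cn}$. Since $n=M^{p-1}\e^{1-p}$,
the theorem follows.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{chart}]
Inside the strip, (\ref{eqrho}) says that
$\partial_\zeta u_\xi=-\frac14\rho(\xi)\rho(\zeta)f(u)$. The boundary conditions say
that $u=\int_\zeta^\xi u_\xi$ and $\int_\zeta^{\zeta+2\pi}u_\xi\,d\xi=0$.
Differentiating the last identity gives, for almost every $\zeta$,
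$$
u_\xi(\zeta+2\pi,\zeta)=u_\xi(\zeta,\zeta)
+\frac{\rho(\zeta)}4\int_\zeta^{\zeta+2\pi}\rho(\xi)f(u(\xi,\zeta))\,d\xi .
$$
So $g(s,\cdot)$ has this jump at $\zeta=s$, and we obtain (\ref{int}). Conversely, by
Fubini's theorem the right side of (\ref{int}) has mean zero in $s$. Hence a solution
of (\ref{int}) gives a solution of (\ref{eqrho}).

Integrating in $s$, (\ref{int}) takes the form
$w=\eta(s)-\eta(\zeta)+{\cal N}_\rho f(w)$. Here ${\cal N}_\rho$ is a bounded linear
operator on $C([0,2\pi]^2)$, quadratic in $\rho$. Existence, uniqueness and analytic
dependence follow from the implicit function theorem.

If $h_1,h_2$ solve the linearization of (\ref{eqrho}) at a solution, the form
$$
(h_1\partial_\xi h_2-h_2\partial_\xi h_1)\,d\xi
-(h_1\partial_\zeta h_2-h_2\partial_\zeta h_1)\,d\zeta
$$
is closed and vanishes on the boundary of the strip. Its integral over a segment
$\zeta={\rm const}$ is $2\Omega$. By Stokes' theorem the evolution preserves $\Omega$.

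Let $\rho=1$. By Duhamel's formula, $g$ depends analytically on small Cauchy data of
finite energy. The differential at $0$ sends the data of the free wave
$\eta(\xi)-\eta(\zeta)$ to $\eta'$, and is an isomorphism. So we have a chart. The
formula for $T_t$ holds because a time translation by $t$ adds $t$ to both $\xi$ and
$\zeta$. Finally, the energy equals its flux through the segment $t=x$. This flux is
$\int_0^\pi\frac12(u_t+u_x)^2+F(u)\,dx$, which is (\ref{H}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{classG}]
The assertions on products, derivatives, integration and division follow at once from
the definition. For the others we may assume that the given series have no constant
term. There is a sequence $1\le L_n=o(n^\alpha)$ such that each given series satisfies
$\|U_l\|\le L_n^{l-1}$ for $2\le l\le n$. Let $U^{(n)}$ be its truncation at degree
$n$. The polynomial maps $g\mapsto L_nU^{(n)}(g/L_n)$ all have the same linear part,
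and are bounded on the ball of radius $1/2$ uniformly in $n$.

Composition, inversion and the solution of implicit equations commute with this
rescaling. Applied to the rescaled maps, they give holomorphic maps which are bounded
on a ball, with bound and radius independent of $n$. The term of degree $n$ of the
result depends only on the truncations. By Cauchy's estimate, after undoing the
rescaling, its norm is at most $C^nL_n^{n-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lap}]
Put $b:=(p-1)a_1$. The equation $dY/d\sigma=-a_1Y^p-a_2Y^{2p-1}$ integrates to
$$
b\sigma=Y^{1-p}h(Y)+c'\log Y ,
$$
where $h$ is real analytic, $h(0)=1$ and $c'$ is real. Substitute
$Y=(b\sigma)^{-\alpha}q$. The implicit function theorem gives $q$, close to $1$, as a
holomorphic function of $\sigma^{-\alpha}$, $\sigma^{-1}$ and $\sigma^{-1}\log\sigma$.
Recall that $\alpha\le1/2$. So, for large $R$, we obtain a solution which is
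holomorphic on the sector $\Sigma:=\{|\arg(\sigma-R)|\le3\pi/4\}$, is real for real
$\sigma$, and satisfies $Y=(b\sigma)^{-\alpha}+O(|\sigma|^{-2\alpha})$.

By Laplace inversion in a sector, $Y(\sigma)=\int_0^\infty e^{-\mu\sigma}\varphi(\mu)\,d\mu$
for ${\rm Re}\,\sigma>R$, where
$$
\varphi(\mu):=\frac1{2\pi i}\int_{\partial\Sigma}e^{\mu\sigma}Y(\sigma)\,d\sigma .
$$
This function is real and continuous, and is $O(\mu^{\alpha-1}e^{R\mu})$. Hankel's
formula for the main term, and the same integral for the remainder, give
$\varphi=b^{-\alpha}\mu^{\alpha-1}/\Gamma(\alpha)+O(\mu^{2\alpha-1})$ as $\mu\to0$. The
convolution equation is the inverse Laplace transform of the differential equation.
\end{proof}

\end{document}
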